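\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{defi}{Definition}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title[Absence of thin decompositions]{Absence of thin decompositions in
non-embeddable $\mathrm{II}_1$-factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that there is a separable $\mathrm{II}_1$-factor $M$ which does not
embed in $R^\omega$ and for which $L^2(M)$ contains infinitely many copies of
the coarse bimodule over any two amenable subalgebras. Neither $M$ nor its
subfactors of finite index are weakly thin, so they have no abelian
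subalgebras of finite multiplicity. These consequences of free entropy thus
occur in a factor that has no matricial microstates.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}
Many $\mathrm{II}_1$-factors are small as bimodules over their amenable
subalgebras. For instance, if $A$ is a Cartan subalgebra of a separable
$\mathrm{II}_1$-factor $M$, then one vector generates $L^2(M)$ as an
$A$-$A$-bimodule (\cite{FeMo}). An abelian subalgebra has {\it finite
multiplicity} if finitely many vectors suffice, and $M$ is {\it weakly thin} if
$L^2(M)$ is a finitely generated $B_0$-$B_1$-bimodule for some amenable
$B_0,B_1\subset M$ (\cite{GePo}, \cite{Po}). Factors with property $\Gamma$
are weakly thin (\cite{GePo}), and so are certain strongly solid factors
(\cite{KrVa}). The known obstructions come from D. Voiculescu's free entropy
(\cite{Vo2}). With its help L. Ge (\cite{Ge}) and K. Dykema (\cite{Dy})
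excluded abelian subalgebras of finite multiplicity from the free group
factors, L. Ge and S. Popa (\cite{GePo}) showed that $\mc{L}(\mb{F}_\infty)$ is
not weakly thin, and M. B. \c Stefan (\cite{St}) extended Dykema's theorem to
subfactors of finite index. B. Hayes (\cite{Ha}) proved that a free group
factor cannot be generated from an amenable subalgebra by repeatedly adjoining
vectors that are singular with respect to the coarse bimodule.

All these proofs count matricial microstates, so they apply only to factors
that embed in an ultrapower $R^\omega$ of the hyperfinite factor. Since the
Connes embedding problem has a negative answer (\cite{JNVWY}), this is a real
restriction. For primeness and for the absence of Cartan subalgebras it was
removed by J. Peterson (\cite{Pe}) and A. Ioana (\cite{Io}). No substitute for
microstates has been found for the bimodule results (see the introductions of
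\cite{Ha} and \cite{HJK}). To our knowledge, it was even open whether every
separable non-embeddable $\mathrm{II}_1$-factor has an abelian subalgebra of
multiplicity one. We show that there is a non-embeddable algebra $P$ such that
$M=P*\mc{L}(\mb{F}_\infty)$ and its subfactors of finite index are not weakly
thin (Corollaries \ref{c1} and \ref{c2}), and such that the conclusion of
Hayes' theorem holds in $M$ (Corollary \ref{c3}). This follows from the
inequality (Theorem \ref{t2})
$$\Big(\sum_{a=1}^\infty\|P_{\mc{W}}x_a\|_2^2\Big)^{1/2}\leq
C\big(1+\sqrt{\dim\mc{W}}\big),$$
where $x_1,x_2,\ldots$ are the semicircular generators of
$\mc{L}(\mb{F}_\infty)$, $C$ is a universal constant, and $P_{\mc{W}}$ is the
projection onto any bimodule $\mc{W}\subset L^2(M)$ over two amenable
subalgebras. The subalgebras may also be non-prime, have property $\Gamma$, or
have a Cartan subalgebra.

For matrix algebras $P$ the inequality comes from a covering argument. We
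express it as a recursively enumerable family of conditions on the trace of
$P$, and then use $\mathrm{MIP}^*=\mathrm{RE}$ to see that this family cannot
characterize embeddability. The last step follows an idea of I. Goldbring and
B. Hart (\cite{GoHa}), which was also applied to invariant random subgroups by
A. Manzoor (\cite{Ma}) and by L. Bowen and M. Chapman (\cite{BoCh}). The
argument gives no concrete description of $P$, and we do not know whether the
conclusions hold for every $P$.

We now fix the notation and collect the facts that will be used. All von Neumann
algebras carry a faithful normal tracial state $\tau$, and inclusions are
unital and trace preserving. For $\xi,\eta\in L^2(N)^d$ put
$\langle\xi,\eta\rangle=\sum_a\tau(\eta_a^*\xi_a)$ and
$\|\xi\|_2^2=\langle\xi,\xi\rangle$. The algebraic tensor product
$N\odot N^\op$ acts on $L^2(N)$ by $(b\otimes c)\#\xi=b\xi c$. A matrix
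$T=(T_{ab})\in\mb{M}_d(N\odot N^\op)$ acts accordingly on $L^2(N)^d$, and we
set $\|T\|_2^2=\sum_{a,b}(\tau\otimes\tau)(T_{ab}^*T_{ab})$. If $N$ is the
algebra $\mb{M}_n$ of complex $n\times n$ matrices, then the Hilbert--Schmidt
norm of $\xi\mapsto T\#\xi$ equals $n\|T\|_2$.

A Hilbert $B_0$-$B_1$-bimodule splits as $\mc{H}=\mc{H}_c\oplus\mc{H}_s$, where
$\mc{H}_c$ embeds in a multiple of the coarse bimodule
$L^2(B_0)\otimes L^2(B_1)$ and $\mc{H}_s$ is disjoint from the coarse bimodule.
The vectors of $\mc{H}_s$ are called {\it singular}. We write $\dim\mc{H}$ for
the Murray--von Neumann dimension of $\mc{H}_c$ over
$B_0\overline{\otimes}B_1^\op$. Thus $\dim\mc{H}\leq v$ if $\mc{H}$ is
generated by $v$ vectors. The von Neumann algebra generated by
$B_0\odot B_1^\op$ on $(L^2(B_0)\otimes L^2(B_1))\oplus\mc{H}$ has the form
$$\mc{N}(\mc{H})=(B_0\overline{\otimes}B_1^\op)\oplus\mc{N}_s,$$
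with $\mc{N}_s$ acting on $\mc{H}_s$. The vector $1\otimes 1$ defines a normal
trace $\tr$ on $\mc{N}(\mc{H})$, which vanishes on $\mc{N}_s$.

Let $X=(X_1,\ldots,X_d)$ be independent $n\times n$ GUE matrices, normalized by
$\mb{E}\,\tau(X_a^2)=1$. As $n\rightarrow\infty$, one has $\|X_a\|\leq 3$ with
probability tending to $1$. Moreover, $X$ converges in moments, in probability,
to a semicircular system free from any given uniformly bounded deterministic
matrices with convergent moments (\cite{Vo1}, \cite{AGZ}). For
$\zeta\in\mb{M}_n^d$ the centered Gaussian variable $\re\langle X,\zeta\rangle$
has variance at most $\|\zeta\|_2^2/n^2$. Hence, if $\mc{K}$ is a subset of the
$\|\cdot\|_2$-unit ball of $\mb{M}_n^d$ containing $0$, and $\nu(\mc{K},s)$ is
the least cardinality of an $s$-net in $\mc{K}$, then Dudley's inequality
(\cite{Du}) reads
\begin{equation}\label{dudley}
\mb{E}\sup_{\zeta\in\mc{K}}\re\langle X,\zeta\rangle\leq
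\frac{C_D}{n}\int_0^1\sqrt{\log\nu(\mc{K},s)}\,ds,
\end{equation}
where $C_D$ is universal.

\section{Estimate of Gaussian width}\label{s2}
We show that a GUE tuple has bounded correlation with the microstates of any
bimodule of bounded dimension. As in \cite{Dy}, \cite{GePo} and
\cite[Lemma 2.1]{St}, the reason is that such microstates lie near a small
number of linear subspaces. We have to put this in a form whose hypotheses can
be listed by an algorithm.

\begin{lema}\label{l1}
For every $T\in\mb{M}_d(\mb{M}_n\odot\mb{M}_n^\op)$ there is a complex subspace
$V\subset\mb{M}_n^d$ such that $\dim_{\mb{C}}V\leq 4n^2\|T\|_2^2$ and
$\operatorname{dist}(\xi,V)\leq 2\|T\#\xi-\xi\|_2$ for all $\xi\in\mb{M}_n^d$.
\end{lema}
\begin{proof}
Regard $T$ as an operator on $\mb{M}_n^d$ and let $V$ be the spectral subspace
of $|1-T|$ for $[0,\frac12]$. The bound on the distance is then clear. For
$\xi\in V$ one has $\|T\#\xi\|_2\geq\frac12\|\xi\|_2$. Summing the squares over
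an orthonormal basis of $V$ gives $\frac14\dim_{\mb{C}}V\leq n^2\|T\|_2^2$.
\end{proof}

A {\it point} of $N$ is a sequence $y=(y_j)_{j\geq 1}$ of contractions in $N$.
Let $\mc{Q}$ be the unital algebra of noncommutative $*$-polynomials in
$t_1,t_2,\ldots$ with coefficients in $\mb{Q}(i)$. For
$T\in\mb{M}_d(\mc{Q}\odot\mc{Q}^\op)$ we denote by $T(y,z)$ the result of
evaluating the left tensor legs at $y$ and the right ones at $z$. If
$p=\sum_w\lambda_ww\in\mc{Q}$ is written as a combination of monomials, put
$$L(p)=\sum_w(|\re\lambda_w|+|\im\lambda_w|)\deg w.$$
Define $L(T)$ in the same way, summing over all entries, with
$\deg(w\otimes w')=\deg w+\deg w'$. If $\|y_j-y_j'\|_2\leq\epsilon$ and
$\|z_j-z_j'\|_2\leq\epsilon$ for the coordinates involved, then
\begin{equation}\label{lip}
\begin{split}
\|p(y)-p(y')\|_2&\leq L(p)\epsilon,\\
\|(T(y,z)-T(y',z'))\#\xi\|_2&\leq L(T)\epsilon\max_a\|\xi_a\|.
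\end{split}
\end{equation}
A {\it condition} $\mc{O}$ on a point $y$ is a finite list of strict polynomial
inequalities, with rational coefficients, in the real and imaginary parts of
the $*$-moments of $y$. The set of points of $\mb{M}_n$ that satisfy $\mc{O}$
is denoted by $\Gamma_n(\mc{O})$. It is invariant under unitary conjugation.

\begin{defi}\label{d1}
An estimate is a quadruple $(\mc{O},F,\epsilon,c)$, where $\mc{O}$ is a
condition, $F$ is a finite set of indices and $\epsilon,c>0$ are rational. It
is true if for all large $n$ there are at most $e^{cn^2}$ subsets of
$\Gamma_n(\mc{O})$, called cells, such that: i) every point of
$\Gamma_n(\mc{O})$ is unitarily conjugate to a point of a cell; ii)
$\|Y_j-Y_j'\|_2\leq\epsilon$ whenever $j\in F$ and $Y,Y'$ lie in the same cell.
\end{defi}

Let $\mc{E}$ be the set of estimates obtained by finitely many applications of
the following rules, in which $0<\delta<1$ is rational. The third rule is a
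finite version of Hayes' treatment of singular vectors (\cite{Ha}).
\begin{itemize}
\item[(a)] If $\mc{O}$ is the condition $\|y_1-y_1^*\|_2<\delta$, then
$(\mc{O},\{1\},2\delta,\delta)\in\mc{E}$.
\item[(b)] Let $(\mc{O},F,\epsilon,c)\in\mc{E}$ and let $F'$ be a finite set of
indices. For $j\in F'$ let $p_j\in\mc{Q}$ involve only variables from $F$ and
satisfy $L(p_j)\epsilon\leq\delta$. Form $\mc{O}'$ by adding to $\mc{O}$ the
inequalities $\|y_j-p_j(y)\|_2<\delta$, $j\in F'$. Then
$(\mc{O}',F',3\delta,c)\in\mc{E}$.
\item[(c)] Let $(\mc{O},F,\epsilon,c)\in\mc{E}$, let
$T\in\mc{Q}\odot\mc{Q}^\op$ involve only variables from $F$, and let
$j,l,K\geq 1$ be integers. Assume that $\epsilon\leq\delta$ and
$KL(T)\epsilon\leq\delta$. Write $g=Ky_l$ and form $\mc{O}'$ by adding to
$\mc{O}$ the inequalities
\begin{gather*}
\|g\|_2<1,\quad\|T(y,y)\|_2<\delta,\quad\|T(y,y)\#g-g\|_2<\delta,\\
\|y_j(g+i)-1\|_2<\delta,\quad\|(g+i)y_j-1\|_2<\delta.
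\end{gather*}
Then $(\mc{O}',F\cup\{j\},12\delta,c+24\delta)\in\mc{E}$.
\end{itemize}

\begin{lema}\label{l2}
The set $\mc{E}$ is recursively enumerable and consists of true estimates.
\end{lema}
\begin{proof}
Each rule involves finitely many rational data and has decidable hypotheses,
which gives the first assertion. We prove the second by induction.

In case (a), $Y_1$ is within $\delta/2$ of its real part, and the latter is
unitarily conjugate to a diagonal matrix. Divide $[-1,1]^n$ into
$\lceil 2/\delta\rceil^n$ cubes of side at most $\delta$. For each cube take as
a cell the points for which $\re Y_1$ is diagonal, with its diagonal in that
cube. In case (b), intersect the old cells with $\Gamma_n(\mc{O}')$ and use
(\ref{lip}).

In case (c), let $\Omega$ be a nonempty intersection of an old cell with
$\Gamma_n(\mc{O}')$ and fix $Y^0\in\Omega$. Lemma \ref{l1}, applied to
$T(Y^0,Y^0)$, gives a subspace $V$ of real dimension at most $8\delta^2n^2$. If
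$Y\in\Omega$ and $G=KY_l$, then $\|T(Y^0,Y^0)\#G-G\|_2\leq 2\delta$ by
(\ref{lip}), so $G$ is within $4\delta$ of the unit ball of $V$. This ball has
a $\delta$-net with at most $(3/\delta)^{8\delta^2n^2}\leq e^{24\delta n^2}$
elements. We can therefore divide $\Omega$ into at most $e^{24\delta n^2}$ new
cells on which $\|G-G'\|_2\leq 10\delta$, where $G'=KY_l'$. For $Y,Y'$ in the
same new cell, the identity
$$Y_j-Y_j'=Y_j\big(1-(G'+i)Y_j'\big)+\big(Y_j(G+i)-1\big)Y_j'+Y_j(G'-G)Y_j'$$
shows that $\|Y_j-Y_j'\|_2\leq 12\delta$.
\end{proof}

\begin{defi}\label{d2}
A test consists of integers $d,K\geq 1$, a rational $r>0$, two estimates
$(\mc{O}_k,F_k,\epsilon_k,c_k)\in\mc{E}$ ($k=0,1$) and a matrix
$T\in\mb{M}_d(\mc{Q}\odot\mc{Q}^\op)$. We require that the left legs of $T$
involve only variables from $F_0$, that the right legs involve only variables
from $F_1$, and that $c_k\leq 1$ and $KL(T)\epsilon_k\leq 1/d$ for $k=0,1$.

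Let $x=(x_1,\ldots,x_d)$ be a self-adjoint tuple in $N$. A solution of the test
in $(N,x)$ consists of points $y,z$ of $N$ satisfying $\mc{O}_0,\mc{O}_1$
respectively, and of a tuple $\eta\in N^d$ with $\|\eta_a\|\leq K$ for all $a$,
such that
\begin{gather}
\|\eta\|_2<1,\quad\|T(y,z)\|_2<r,\quad\|T(y,z)\#\eta-\eta\|_2<\frac1d,
\label{sol1}\\
\re\langle x,\eta\rangle>C(1+r).\label{sol2}
\end{gather}
\end{defi}

Here $C$ is an integer which is fixed, once and for all, by the next lemma.

\begin{lema}\label{l3}
There is a universal integer $C$ with the following property. For every test
and all sufficiently large $n$, the test has no solution in $(\mb{M}_n,X)$ with
probability at least $\frac13$, where $X$ is a GUE $d$-tuple.
\end{lema}
\begin{proof}
By Lemma \ref{l2} both estimates of the test are true, so there are at most
$e^{2n^2}$ pairs of cells $(\Omega_0,\Omega_1)$. For each pair choose, whenever
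possible, $(Y^0,Z^0)\in\Omega_0\times\Omega_1$ with $\|T(Y^0,Z^0)\|_2<r$. Let
$V$ be the subspace that Lemma \ref{l1} associates with $T(Y^0,Z^0)$; its real
dimension is at most $8r^2n^2$. For the remaining pairs take $V=\{0\}$. Put
$$\mc{K}=\bigcup_V\{U_0\zeta U_1^*:\ U_0,U_1\in\mb{M}_n\mbox{ unitary},\
\zeta\in V,\ \|\zeta\|_2\leq 1\}.$$
If there is no pair of cells, then there is no solution, so we may assume that
$0\in\mc{K}$.

Suppose that $(Y,Z,\eta)$ is a solution. Choose unitaries $U_0,U_1$ such that
$Y'=U_0^*YU_0$ and $Z'=U_1^*ZU_1$ belong to cells $\Omega_0$ and $\Omega_1$,
and let $\eta'=U_0^*\eta U_1$. The triple $(Y',Z',\eta')$ still satisfies
(\ref{sol1}). In particular, $(Y^0,Z^0)$ has been chosen for this pair of
cells, and (\ref{lip}) gives $\|T(Y^0,Z^0)\#\eta'-\eta'\|_2\leq 2/d$. Hence
$\eta$ is within $4/d$ of $\mc{K}$, and
\begin{equation}\label{width}
\re\langle X,\eta\rangle\leq\sup_{\zeta\in\mc{K}}\re\langle X,\zeta\rangle
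+\frac4d\|X\|_2.
\end{equation}

For $0<s\leq 1$, a comparison of volumes shows that the unitary group has an
$\frac s3$-net in the operator norm with at most $(9/s)^{2n^2}$ elements, and
that the unit ball of each $V$ has an $\frac s3$-net with at most
$(9/s)^{8r^2n^2}$ elements. Consequently
$$\log\nu(\mc{K},s)\leq 2n^2+(4+8r^2)n^2\log\frac9s\leq
8(1+r)^2n^2\log\frac9s.$$
By (\ref{dudley}), the supremum in (\ref{width}) has expectation at most
$C_0(1+r)$, with $C_0$ universal. It is nonnegative, so it is at most
$2C_0(1+r)$ with probability at least $\frac12$. Also $\|X\|_2\leq 2\sqrt d$
with probability tending to $1$. When both events occur, (\ref{width})
contradicts (\ref{sol2}) for any integer $C\geq 2C_0+8$.
\end{proof}

\section{Absence of thin decompositions}\label{s3}
Let $\Lambda_{k,l}$ be the free product of $k$ copies of
$(\mb{Z}/2\mb{Z})^l$. A {\it trace} on this group is a normalized, conjugation
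invariant, positive definite function $\sigma$, extended linearly to the group
algebra. It is {\it matricial} if it is the normalized character of a finite
dimensional unitary representation. We use the theorem of Z. Ji, A. Natarajan,
T. Vidick, J. Wright and H. Yuen in its synchronous form.

\begin{teo}[\cite{JNVWY}; see also \cite{GoHa}]\label{t1}
There is an algorithm which assigns to each Turing machine integers $k,l$ and a
self-adjoint element $f\in\mb{Q}[\Lambda_{k,l}]$ with the following property.
The supremum of $\sigma(f)$ over the matricial traces $\sigma$ equals $1$ if
the machine halts, and is at most $\frac12$ otherwise.
\end{teo}

In the language of games,
$f=\sum\mu(q,q')D(q,q',a,a')\,e^q_ae^{q'}_{a'}e^q_a$, where $\mu$ is the
distribution of the questions, $D$ is the decision predicate, and the $e^q_a$
are the minimal projections in the group algebra of the $q$-th free factor.

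From now on $x_1,x_2,\ldots$ is a semicircular system with $\tau(x_a^2)=1$ that
generates $\mc{L}(\mb{F}_\infty)$. Solutions of tests are understood with
respect to $(x_1,\ldots,x_d)$, and $\omega$ is a free ultrafilter on $\mb{N}$.

\begin{lema}\label{l4}
There is a separable tracial von Neumann algebra $P$ which does not embed in
$R^\omega$, such that no test has a solution in
$(P*\mc{L}(\mb{F}_\infty))^\omega$.
\end{lema}
\begin{proof}
For a trace $\sigma$ on $\Lambda=\Lambda_{k,l}$, let $P_\sigma$ be the von
Neumann algebra of its GNS representation and let
$M_\sigma=P_\sigma*\mc{L}(\mb{F}_\infty)$. We first describe the traces for
which some test has a solution.

Let $\mc{R}$ be the $*$-algebra over $\mb{Q}(i)$ freely generated by $\Lambda$
and by self-adjoint variables $s_1,s_2,\ldots$. It maps to $M_\sigma$ by
$s_a\mapsto x_a$. For $p\in\mc{R}$, the triangle inequality provides a
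computable rational number $|p|$ that bounds the norm of $p$ in every
$*$-representation in which the variables occurring in $p$ have norm at most
$3$. Call $p\,q(p^*p)$ a {\it formal contraction} if $q\in\mb{Q}[t]$ and
$tq(t)^2\leq 1$ on $[0,|p|^2]$. Formal contractions have norm at most $1$ in
all these representations, and an algorithm can list them. Their images are
$\|\cdot\|_2$-dense in the unit ball of $M_\sigma$. Indeed, by Kaplansky's
theorem it suffices to approximate an element $p$ whose image has norm at most
$1$, and for this one takes $q$ uniformly close to $\min(1,t^{-1/2})$ on
$[0,|p|^2]$.

Let $\theta$ be a test. Let $\alpha$ assign formal contractions to
$\eta_1/K,\ldots,\eta_d/K$ and to the finitely many coordinates of $y$ and $z$
that occur in $\theta$. Denote by $\mc{U}(\theta,\alpha)$ the set of traces
$\sigma$ for which $\alpha$ gives a solution of $\theta$ in $M_\sigma$. By
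freeness, the trace in $M_\sigma$ of a monomial of $\mc{R}$ is a computable
polynomial in finitely many values of $\sigma$. Therefore
$\mc{U}(\theta,\alpha)$ is defined by finitely many strict rational polynomial
inequalities in the real and imaginary parts of values of $\sigma$, and these
inequalities can be computed from $k,l,\theta,\alpha$. By Lemma \ref{l2}, the
pairs $(\theta,\alpha)$ can be listed by an algorithm.

Let $\mc{S}_{k,l}$ be the set of traces that belong to no
$\mc{U}(\theta,\alpha)$. If $\sigma\in\mc{S}_{k,l}$, then no test has a
solution in $M_\sigma^\omega$. Indeed, apart from the operator norm bounds, a
solution is defined by finitely many strict moment inequalities. A solution in
$M_\sigma^\omega$ thus yields one in $M_\sigma$, and then, by density, one made
of formal contractions.

Every matricial trace belongs to $\mc{S}_{k,l}$. To see this, suppose that the
normalized character of $\rho:\Lambda\rightarrow\mb{M}_m$ lies in
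$\mc{U}(\theta,\alpha)$. For $n$ divisible by $m$, evaluate $\alpha$ at
$\rho\otimes 1_{n/m}$ and at independent GUE matrices $X_a$. By asymptotic
freeness this is a solution of $\theta$ in $(\mb{M}_n,X)$ with probability
tending to $1$, contrary to Lemma \ref{l3}.

It remains to find $k,l$ and $\sigma\in\mc{S}_{k,l}$ such that $P_\sigma$ does
not embed in $R^\omega$. Assume that there are none. Finite partitions of unity
lift from $R^\omega$ to $R$, where they can be approximated by partitions in
matrix subalgebras. Hence every trace in every $\mc{S}_{k,l}$ is a pointwise
limit of matricial traces. Given a Turing machine, let $k,l,f$ be as in Theorem
\ref{t1}. The machine then halts if and only if the set
$$\{\sigma\in\mc{S}_{k,l}:\ \sigma(f)\geq\tfrac34\}$$
is nonempty.

This set is cut out of the compact space
$\{\lambda\in\mb{C}:|\lambda|\leq 1\}^\Lambda$ by a sequence of closed rational
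semialgebraic constraints, each involving finitely many coordinates, which an
algorithm can list. They are: $\sigma(1)=1$; $\sigma(gh)=\sigma(hg)$ for
$g,h\in\Lambda$; $\sigma(p^*p)\geq 0$ for $p\in\mb{Q}(i)[\Lambda]$;
$\sigma(f)\geq\frac34$; and the negations of the systems defining the sets
$\mc{U}(\theta,\alpha)$. By compactness, the set is empty if and only if some
finite initial part of the list is inconsistent. The consistency of a finite
part is decidable by Tarski's theorem (\cite{Ta}). The machines that do not
halt would thus form a recursively enumerable set, which is false.
\end{proof}

We fix $P$ as in Lemma \ref{l4} and put $M=P*\mc{L}(\mb{F}_\infty)$. This is a
separable $\mathrm{II}_1$-factor that does not embed in $R^\omega$. The
subalgebras to which our inequality applies are described by means of Hayes'
singular subspace (\cite{Ha}).

\begin{defi}\label{d3}
A von Neumann subalgebra $D\subset M^\omega$ is saturated if every singular
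vector of the $D$-$D$-bimodule $L^2(M^\omega)$ lies in $L^2(D)$. For a
self-adjoint $b\in M^\omega$, let $D_b$ be the intersection of the saturated
subalgebras containing $b$. A von Neumann subalgebra of $M^\omega$ is
elementary if it is contained in some $D_b$.
\end{defi}

A vector that is singular over a subalgebra is singular over any larger one,
because coarse bimodules restrict to subbimodules of multiples of coarse
bimodules. It follows that $D_b$ is itself saturated. Unitary conjugates of
elementary subalgebras are elementary.

A saturated algebra $D$ contains every unitary $u$ such that $uAu^*\subset D$
for some diffuse $A\subset D$. Indeed, if $p_1,\ldots,p_m\in A$ are projections
of trace $1/m$ with sum $1$, then $\sum_jup_ju^*\otimes p_j$ is a projection of
trace $1/m$ that fixes the vector $u$. These projections tend strongly to $0$
on $L^2(M^\omega)_c$, so $u$ is singular. Thus $B\subset M^\omega$ is
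elementary if it has a regular diffuse separable abelian subalgebra, if it is a
tensor product of two diffuse algebras, or if it commutes with a Haar unitary
of $M^\omega$. The last case covers the subfactors of $M$ with property
$\Gamma$. It also covers every separable amenable $B\subset M^\omega$. Such a
$B$ is generated by an increasing sequence of finite dimensional algebras
(\cite{Co}), each of them commutes with a Haar unitary, and a diagonal argument
gives a Haar unitary that commutes with all of them.

\begin{lema}\label{l5}
Let $B\subset M^\omega$ be elementary, let $\mc{F}$ be a finite set of
contractions in $B$ and let $\gamma>0$. Then there are
$(\mc{O},F,\epsilon,c)\in\mc{E}$ with $\epsilon,c\leq\gamma$ and a point $y$ of
$M^\omega$ satisfying $\mc{O}$, such that $\mc{F}\subset\{y_j:j\in F\}$.
\end{lema}
\begin{proof}
Call a set $S$ of contractions in $M^\omega$ admissible if the conclusion holds
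for all finite $\mc{F}\subset S$ and all $\gamma>0$. Let $B\subset D_b$, where
we may assume that $\|b\|\leq 1$. Rule (a) shows that $\{b\}$ is admissible, and
by Zorn's lemma $b$ belongs to a maximal admissible set $S$. It suffices to
prove that $S$ is the unit ball of a saturated algebra. Note that an estimate
involves only finitely many coordinates of $y$, so the others may be redefined
at will.

Let $D$ be the von Neumann algebra generated by $S$ and $1$, and fix a rational
$0<\delta<1$. Given finitely many contractions in $D$, approximate each of them
within less than $\delta$ by a $*$-polynomial over $\mb{Q}(i)$ in a finite set
$\mc{F}_0\subset S$. After these polynomials have been chosen, use the
admissibility of $S$ for $\mc{F}_0$, with $c\leq\delta$ and with $\epsilon$ as
small as rule (b) requires. Place the given contractions in unused coordinates
and apply that rule. Since $\delta$ is arbitrary, the unit ball of $D$ is
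admissible, hence equal to $S$.

The singular subspace of the $D$-$D$-bimodule $L^2(M^\omega)$ is invariant
under taking adjoints. So let $\xi=\xi^*$ be singular with $\|\xi\|_2<1$, and
put $w=(\xi+i)^{-1}$. Fix a finite set $\mc{F}\subset S$ and a rational
$0<\delta<1$. Approximating the unit of $\mc{N}_s$ strongly by elements of
$D\odot D^\op$, we find $T_0\in D\odot D^\op$ with $\|T_0\|_2<\delta$ and
$\|T_0\#\xi-\xi\|_2<\delta$. Next choose $g\in M^\omega$ so close to $\xi$ that
$$\|g\|_2<1,\quad\|g-\xi\|_2<\delta,\quad\|T_0\#g-g\|_2<\delta,$$
and choose an integer $K\geq\max(1,\|g\|)$. Since $w(g+i)-1=w(g-\xi)$, we have
$\|w(g+i)-1\|_2<\delta$, and likewise $\|(g+i)w-1\|_2<\delta$.

Write $T_0=K'\sum_{k=1}^mb_k\otimes b_k'$ with $K'\in\mb{N}$ and
$b_k,b_k'\in S$. Use the admissibility of $S$ for
$\mc{F}\cup\{b_k,b_k':k\leq m\}$, with $\gamma=\delta/(2mKK')$. Then
$T_0=T(y,y)$ for some $T\in\mc{Q}\odot\mc{Q}^\op$ in the variables from $F$,
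with $L(T)\leq 2mK'$. Set $y_j=w$ and $y_l=g/K$ for two unused indices and
apply rule (c). We obtain the conclusion for $\mc{F}\cup\{w\}$ with
$\gamma=25\delta$. Thus $S\cup\{w\}$ is admissible. By maximality $w\in D$,
hence $\xi\in L^2(D)$, and $D$ is saturated.
\end{proof}

\begin{teo}\label{t2}
Let $B_0,B_1\subset M^\omega$ be elementary and let
$\mc{W}\subset L^2(M^\omega)$ be a closed $B_0$-$B_1$-subbimodule. Then
$$\Big(\sum_{a=1}^\infty\|P_{\mc{W}}x_a\|_2^2\Big)^{1/2}\leq
C\big(1+\sqrt{\dim\mc{W}}\big).$$
\end{teo}
\begin{proof}
We may assume that $\dim\mc{W}<\infty$. Fix a rational $r>\sqrt{\dim\mc{W}}$,
an integer $d\geq 1$ and $\xi\in\mc{W}^d$ with $\|\xi\|_2<1$. It is enough to
show that $\re\langle x,\xi\rangle\leq C(1+r)$, where $x=(x_1,\ldots,x_d)$.

Let $\mc{A}=\mb{M}_d(B_0\overline{\otimes}B_1^\op)$, with the trace $\Tr$ for
which $\Tr(1)=d$. Let $\xi_c$ be the component of $\xi$ in $\mc{W}_c^d$ and let
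$e\in\mc{A}$ be the support of its vector functional. The module
$\overline{\mc{A}\xi_c}$ is isomorphic to $L^2(\mc{A})e$, and $\mc{W}_c^d$ has
dimension $\dim\mc{W}$ over $(\mc{A},\Tr)$. Hence $\Tr(e)\leq\dim\mc{W}<r^2$.
The projection $e\oplus 1\in\mb{M}_d(\mc{N}(\mc{W}))$ fixes $\xi$. Approximate
it strongly, on $\xi$ and on the $d$ copies of the vector $1\otimes 1$. This
gives $T_0\in\mb{M}_d(B_0\odot B_1^\op)$ with
$$\|T_0\|_2<r,\qquad\|T_0\#\xi-\xi\|_2<\frac1d.$$

Let $\eta\in(M^\omega)^d$ be so close to $\xi$ that $\|\eta\|_2<1$ and
$\|T_0\#\eta-\eta\|_2<1/d$, and let $K\geq 1$ be an integer bounding the norms
$\|\eta_a\|$. Write the entries of $T_0$ as sums of terms $K'b\otimes b'$, with
a common $K'\in\mb{N}$ and with contractions $b\in B_0$, $b'\in B_1$. Let
$m\geq 1$ be the total number of terms. Apply Lemma \ref{l5} to the elements
$b$, and separately to the elements $b'$, with $\gamma=1/(2dmKK')$. We get two
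estimates in $\mc{E}$ and points $y,z$ satisfying their conditions, such that
$T_0=T(y,z)$ for a matrix $T$ with $L(T)\leq 2mK'$. These data form a test, and
$(y,z,\eta)$ meets all the requirements for a solution except possibly
(\ref{sol2}). By Lemma \ref{l4}, (\ref{sol2}) must fail. Letting $\eta$ tend to
$\xi$, we obtain $\re\langle x,\xi\rangle\leq C(1+r)$.
\end{proof}

\begin{cor}\label{c1}
If $B_0,B_1\subset M$ are elementary, for instance amenable, then the
$B_0$-$B_1$-bimodule $L^2(M)_c$ is isomorphic to
$(L^2(B_0)\otimes L^2(B_1))^{\oplus\infty}$. In particular, the non-embeddable
factor $M$ is not weakly thin, and $\infty$ belongs to the Puk\'anszky
invariant of each of its maximal abelian subalgebras.
\end{cor}
\begin{proof}
Let $\mc{N}=\mc{N}(L^2(M))$ and let $\varphi$ be a weak$^*$ cluster point, as
$d\rightarrow\infty$, of the states
$\frac1d\sum_{a\leq d}\langle\,\cdot\,x_a,x_a\rangle$ on $\mc{N}$. If
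$e\in\mc{N}$ is a projection, then the bimodule $\mc{W}$ generated by
$ex_1,\ldots,ex_d$ has dimension at most $d\tr(e)$, and
$\|ex_a\|_2\leq\|P_{\mc{W}}x_a\|_2$. Theorem \ref{t2} gives
$$\frac1d\sum_{a\leq d}\|ex_a\|_2^2\leq
C^2\big(d^{-1/2}+\tr(e)^{1/2}\big)^2.$$
Hence $\varphi\leq C^2\tr$, so $\varphi$ is normal. For $b,b'\in M$, freeness
and approximation by elements of $P*\{x_1,\ldots,x_m\}''$ show that
$\tau(x_abx_ab')\rightarrow\tau(b)\tau(b')$ as $a\rightarrow\infty$. Thus
$\varphi=\tr$ on $B_0\odot B_1^\op$, and by normality on all of $\mc{N}$.

Let $q$ be a central projection of $B_0\overline{\otimes}B_1^\op$ such that
$\dim qL^2(M)_c<\infty$. Theorem \ref{t2} gives $\sum_a\|qx_a\|_2^2<\infty$, so
$\tr(q)=\varphi(q)=0$ and $q=0$. The center valued dimension of the separable
module $L^2(M)_c$ is therefore infinite everywhere, which proves the first
assertion. The others follow from it, the last one because $L^2(A)$ is singular
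when $A$ is diffuse.
\end{proof}

To pass to subfactors we use a Pimsner--Popa basis, as in \cite{St}.

\begin{cor}\label{c2}
If $N\subset M$ is a subfactor of finite index and $B_0,B_1\subset N$ are
elementary, then $L^2(N)$ has infinite dimension as a $B_0$-$B_1$-bimodule. In
particular, $N$ is not weakly thin and has no abelian subalgebra of finite
multiplicity.
\end{cor}
\begin{proof}
Suppose that $\dim L^2(N)<\infty$. For each unitary $u\in M$, the space
$uL^2(N)$ is a $uB_0u^*$-$B_1$-bimodule of the same dimension, so
$\|E_N(u^*x_a)\|_2\rightarrow 0$ by Theorem \ref{t2}. By linearity the same
holds for every $u\in M$. There are finitely many elements $m_j\in M$ such that
$x_a=\sum_jm_jE_N(m_j^*x_a)$ for all $a$ (\cite{PiPo}). It follows that
$\|x_a\|_2\rightarrow 0$, which is absurd.
\end{proof}

\begin{cor}\label{c3}
Every diffuse elementary subalgebra $B\subset M$ is contained in a proper von
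Neumann subalgebra $\widehat B\subset M$ such that
$$L^2(M)\ominus L^2(\widehat B)\simeq
(L^2(\widehat B)\otimes L^2(\widehat B))^{\oplus\infty}$$
as $\widehat B$-$\widehat B$-bimodules. Hence $M$ cannot be generated from $B$
by adjoining singular vectors, even transfinitely many times.
\end{cor}
\begin{proof}
Let $B\subset D_b$ and put $\widehat B=D_b\cap M$. A vector of $L^2(M)$ that is
singular over $\widehat B$ is singular over $D_b$, so it lies in
$L^2(D_b)\cap L^2(M)=L^2(\widehat B)$. Conversely, $L^2(\widehat B)$ is
singular because $\widehat B$ is diffuse. Thus
$L^2(M)\ominus L^2(\widehat B)=L^2(M)_c$, and Corollary \ref{c1} applies with
$B_0=B_1=\widehat B$.
\end{proof}

The last corollary, and only this one, uses the isomorphism
$\mc{L}(\mb{F}_2)\simeq\mc{L}(\mb{F}_\infty)$ from the preprint \cite{OAI}. The
class of algebras in its statement is strictly larger than the class of diffuse
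separable subalgebras of $R^\omega$.

\begin{cor}\label{c4}
If $Q_1,Q_2$ are diffuse separable von Neumann algebras that embed in
$M^\omega$, then $Q_1*Q_2$ is not weakly thin.
\end{cor}
\begin{proof}
Write $\{x_{2a}:a\geq 1\}''=A_1*A_2$ with $A_k\simeq\mc{L}(\mb{Z})$. Then
$M=M_0*A_1*A_2$, where $M_0\simeq M\simeq M*\mc{L}(\mb{Z})$, so $M_0$ contains
two free copies $M_1,M_2$ of $M$. Embed $Q_k$ in $(M_k*A_k)^\omega$. Any two
Haar unitaries in the ultrapower of a $\mathrm{II}_1$-factor are unitarily
conjugate, so we can arrange that $A_k\subset Q_k$. The algebras
$(M_1*A_1)^\omega$ and $(M_2*A_2)^\omega$ are free in $M^\omega$. Hence $Q_1$
and $Q_2$ generate a copy $N$ of $Q_1*Q_2$ that contains every $x_{2a}$. If
$B_0,B_1\subset N$ are amenable, then Theorem \ref{t2}, applied to
$\mc{W}=L^2(N)$, shows that $\dim L^2(N)=\infty$.
\end{proof}

\end{document}
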